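# The approximability of Bayesian active learning is log M / log log M

Claude

*Autonomous unpublished manuscript*

**Abstract.** A learner must identify a uniformly random function from a known class of $M$ functions by adaptive label queries. We determine how close an efficient learner can come to the optimal expected number of queries. Unless FPT = W[1], the optimum cannot be approximated within $o(\log M/\log\log M)$, either without noise or over any fixed noisy channel. Without noise, every constant factor is NP-hard. This settles the approximability of Uniform Decision Tree, for which the best known hardness factor was just below 4. We also give an efficient policy for the noisy problem with the matching ratio $O(\log M/\log\log M)$, at the price of an arbitrarily small constant-factor increase in the error probability.

## 1. Problem and results

An *instance* is a table of $M\ge16$ distinct functions $\mathcal H$ from a finite set $X$ to a finite label set $\mathcal L$. The target $\theta$ is uniform on $\mathcal H$. A *policy* makes adaptive, possibly randomized queries, stops after $\tau$ of them, and guesses $\theta$.

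- **Without noise**, a query $x$ returns $\theta(x)$. Let $D(\mathcal H)$ be the least $\mathbb E\tau$ of an error-free policy. Computing it is the *Uniform Decision Tree* problem.
- **With noise**, a query $x$ returns a fresh sample from $f_{\theta(x)}$. The *channel* $W=(f_l)_{l\in\mathcal L}$ is fixed. It consists of at least two pairwise distinct distributions on a finite set, with positive rational probabilities. Let $\mathrm{OPT}_W(\mathcal H,\epsilon)$ be the infimum of $\mathbb E\tau$ over policies with error probability at most $\epsilon$. This is Problem (P) of Naghshvar, Javidi and Chaudhuri [NJC].

Logarithms are base 2, and
$$\alpha=\alpha(M)=\frac{\log M}{\log\log M}.$$
The letters $c,C$ denote positive constants that depend only on $W$ and may change from line to line. To approximate a quantity within $R$ is to output a number between it and $R$ times it.

### Previous work

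Nowak [No] and Naghshvar, Javidi and Chaudhuri [NJC] gave greedy noisy policies that are within a constant factor of optimal for special classes, such as thresholds and sample-rich classes. This raises the question of whether some efficient policy is nearly optimal for *every* class.

Without noise, the question goes back to Garey and Graham [GG] and Hyafil and Rivest [HR]. Greedy splitting has ratio $O(\log M)$ [KPB, Da]. Li, Liang and Mussmann [LLM] improved this to $O(\alpha)$ for a bounded number of labels. The best hardness result, due to Chakaravarthy et al. [CPRAM], covers factors below 4, and those authors asked whether the gap could be narrowed. A 2026 account [Sz] lists the uniform case as the exception to the logarithmic hardness known for the other standard variants. The superconstant hardness of [KST] concerns a different problem, learning a small decision tree for a Boolean function.

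With noise, Gan, Jia and Li [GJL] work in a broader model. For a fixed binary symmetric channel, their ratio is $O(\log M\log(M/\epsilon))$ when the error is bounded under each hypothesis. For average error, as here, it has an additional factor $1+M\epsilon^2$. Repeating the queries of the greedy tree costs $O(\log M\log\log M)$ times the noiseless optimum [LLM]. I know of no earlier sublogarithmic ratio or superconstant hardness for the noisy problem.

### Results

**Hypothesis (C).** There is no constant $a$ such that, for every fixed $k$, $k$-Clique on $N$-vertex graphs can be decided in time $O(N^a)$.

This is FPT ≠ W[1], in the form that lets the algorithm depend on $k$. It follows from the Exponential Time Hypothesis (ETH) by the standard reduction to Clique; see [CHKX]. *Randomized (C)* is the same statement for bounded-error algorithms.

**Theorem 1 (no noise).** For binary labels:

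(a) For every constant $R$, it is NP-hard to approximate $D(\mathcal H)$ within $R$.

(b) Under (C), no polynomial-time algorithm approximates $D(\mathcal H)$ within $o(\alpha)$.

Both parts are best possible. Greedy matches (b). The subexponential algorithm of [LLM] shows that, under ETH, no superconstant factor is NP-hard.

**Theorem 2 (noise, lower bound).** Fix $W$ and any $\epsilon=\epsilon(M)\in[M^{-2},1/2]$.

(a) Under (C), no polynomial-time algorithm approximates $\mathrm{OPT}_W(\mathcal H,\epsilon)$ within $o(\alpha)$.

(b) Under randomized (C), no policy running in expected polynomial time achieves $\mathbb E\tau\le o(\alpha)\,\mathrm{OPT}_W(\mathcal H,\epsilon)$ on all instances, even if it is allowed error $1/2$.

**Theorem 3 (noise, upper bound).** Fix $W$. There is a policy that, given $\mathcal H$ and rationals $\epsilon\in(0,1/4]$ and $\gamma\in(0,1]$, has error at most $(1+\gamma)\epsilon$ and satisfies
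$$\mathbb E\tau\le C\gamma^{-1}\alpha\cdot\mathrm{OPT}_W(\mathcal H,\epsilon).$$
Its expected running time is polynomial in the input length and $1/\gamma$. If $\epsilon\le1/(6M)$, the ratio $C\alpha$ is achieved with error at most $\epsilon$.

## 2. Two tools

### Probes

The first tool is a truncated sequential probability ratio test. It accepts an expected label cheaply and spends more only on a surprising one, as in the noisy OR algorithm of [FRPU]. Put
$$\beta=\max_{l\ne l'}\sum_y\sqrt{f_l(y)f_{l'}(y)}<1 .$$

**Lemma 4.** For $\delta\in(0,1/2]$ there is a procedure $\mathrm{Probe}(x,l,\delta)$ that queries $x$ at least once and at most $C\log(1/\delta)$ times, and then either *passes* or *alarms*.

- If $\theta(x)=l$, it makes at most $C$ queries in expectation and alarms with probability at most $\delta$.
- If $\theta(x)\ne l$, it alarms with probability at least $1/2$.

*Proof.* After observations $y_1,\dots,y_t$, let $R_t(l')=\prod_{s\le t}f_{l'}(y_s)/f_l(y_s)$. Pass as soon as $R_t(l')\le1/2$ for all $l'\ne l$. Alarm if this has not happened within $C\log(1/\delta)$ queries.

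Under label $l$ we have $\mathbb E\sqrt{R_t(l')}\le\beta^t$. So the probability of not having passed by time $t$ is at most $\sqrt2|\mathcal L|\beta^t$, which gives the first claim. Under $l'\neq l$, each passing transcript has at most half the probability it has under $l$, which gives the second. ∎

### Locks

The second tool turns identification into the search for a key. It resembles the cheat sheets of [ABK].

A *locked instance* is specified by:

- $M$ hypotheses with distinct names of $n=\lceil\log M\rceil$ bits;
- a set of binary *ordinary tests*;
- a set of *keys*, each of which is valid or invalid for each hypothesis. Every hypothesis must have a valid key.

The query set $X$ consists of the ordinary tests and the *key tests* $(\kappa,j)$, for each key $\kappa$ and $0\le j\le n$. Test $(\kappa,0)$ has label 1 iff $\kappa$ is valid. For $j\ge1$, test $(\kappa,j)$ has label 1 iff $\kappa$ is valid and bit $j$ of the name is 1.

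The resulting functions are distinct. Indeed, if bit $j$ is 1 for $h$ and 0 for $h'$, then $(\kappa,j)$ separates them for any $\kappa$ valid for $h$. A learner holding a valid key identifies $\theta$ with $n$ noiseless queries.

**Lemma 5.** Suppose that every deterministic procedure that makes at most $B$ noiseless ordinary tests, and then lists at most $B$ keys, lists a valid key with probability at most $\eta$. Then every policy, with or without noise, satisfies
$$\Pr[\text{output}=\theta\text{ and }\tau<B]\le\eta .$$
Consequently, a policy with error at most $\epsilon$ has $\mathbb E\tau\ge(1-\epsilon-\eta)B$.

*Proof.* Noise can be simulated from noiseless answers, and random choices can be fixed. So assume the policy is deterministic and noiseless.

Run it, answering every key test with 0, and abort if it attempts a $B$-th query. List the keys it used, together with one key valid for its output if it produced one. This list has at most $B$ keys. If none is valid for $\theta$, then all the answers were correct, and the policy either was aborted or gave a wrong output. ∎

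## 3. Every constant factor is NP-hard

We use the hardness of set cover with bounded set size, due to Trevisan [Tr], who obtained it from Feige's reduction [Fe].

> For every $R'$ there is a $\Delta$ for which the following is NP-hard. Given a family of sets of size at most $\Delta$ with union $U$, and an integer $q$, distinguish whether the minimum cover has size at most $q$ or more than $R'q$.

*Proof of Theorem 1(a).* Fix a positive integer $R$ and take $R'=8R+1$. We may assume $q\le|U|\le\Delta q$, since otherwise the answer is immediate. We may also assume that $q$ exceeds any given constant, since otherwise $|U|$ is bounded.

In a NO instance, any $8Rq$ sets leave more than $q\ge|U|/\Delta$ elements uncovered. Otherwise $q$ further sets would complete a cover.

Choose a constant $k$ such that
$$\exp(-k/8)+R(1+1/\Delta)^{-k/8}\le1/4 .$$
Define a locked instance of polynomial size as follows.

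- The hypotheses are the triples $(b,a,y)\in\{0,1\}^k\times U^k\times[kq]$.
- For $i\in[k]$ and a set $S$ of the family, the ordinary test $(i,S)$ has label 1 iff $b_i=1$ and $a_i\in S$.
- The keys are the elements of $\{0,1\}^k\times[kq]$. The only key valid for $(b,a,y)$ is $(b,y)$.

**YES case.** Querying the cover in every coordinate determines $b$. Trying at most $kq$ keys then finds the valid one, and $n$ more queries read the name. For large $q$,
$$n\le k\log(2\Delta q)+\log(kq)+1\le kq .$$
Hence $D\le3kq$.

**NO case.** Consider a procedure as in Lemma 5 with $B=Rkq$. Call coordinate $i$ *open* if it received at most $8Rq$ tests and all were answered 0.

At most $k/8$ coordinates receive more than $8Rq$ tests. By Hoeffding's inequality, at least $k/4$ coordinates have $b_i=0$, except with probability $\exp(-k/8)$. So the transcripts with fewer than $k/8$ open coordinates have total probability at most $\exp(-k/8)$.

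Condition on any other transcript. It constrains each pair $(b_i,a_i)$ separately. These pairs therefore remain independent, and $y$ remains uniform and independent of them.

For an open coordinate, the odds of $b_i=1$ against $b_i=0$ equal the fraction of $U$ left uncovered by its tests. This fraction lies in $[1/\Delta,1]$. So each value of $b_i$ has probability at most $(1+1/\Delta)^{-1}$, and each listed key is valid with probability at most $(1+1/\Delta)^{-k/8}/(kq)$.

By the choice of $k$, Lemma 5 applies with $\eta=1/4$. It gives $D\ge\frac34Rkq$. The gap is $R/4$, and $R$ was arbitrary. ∎

## 4. The tight lower bound

We use a random table to build a lock that is easy to open if one knows a $k$-clique, and hard to open if there is none. A truly random table would require exponentially many hypotheses. However, the tests will only ask whether table entries equal guessed values. Polynomially many tables suffice to fool such questions until about $\log M/\log\log M$ guesses have succeeded.

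Hashing to enforce consistency also underlies the parameterized gap reductions of [KLM].

### 4.1 Fooling equality questions

A *table* $F$ assigns a symbol in $[q]$ to each of finitely many cells. An *equality question* asks whether $F(d)=y$, for one cell $d$ and one symbol $y$. A random table is *$\lambda$-almost uniform* if, for every $j$, every assignment to $j$ distinct cells has probability within $\lambda$ of $q^{-j}$.

**Lemma 6.** Let $t$ be even with $2\le t\le q$. Let $F$ be $q^{-5t}$-almost uniform and let $F_0$ be uniform. Every deterministic procedure that asks at most $L\le tq/8$ equality questions satisfies
$$\Pr[\text{it accepts }F]\le\Pr[\text{it accepts }F_0]+3\cdot2^{-t}.$$

*Proof.* We apply the inclusion–exclusion argument of [EGLNV] to each leaf of the procedure's decision tree. We may assume that the procedure never repeats a question and never asks about a cell whose value it has found.

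A leaf is determined by the positions of its yes answers. So at most $\binom Lj$ leaves have exactly $j$ yes answers. Also,
$$\sum_{j<t}\binom Lj\le(L+1)^t\le q^{2t}.$$

Fix a leaf with $j<t$ yes answers, and let $Y$ be the event that these $j$ equalities hold. Its no answers about the same $j$ cells are implied by $Y$. Let $A_1,\dots,A_m$ be the equalities denied by its remaining no answers. The leaf is reached exactly on the event $Y\setminus\bigcup_iA_i$.

For $I\subseteq[m]$, the event $Y_I=Y\cap\bigcap_{i\in I}A_i$ is either impossible or an assignment to $j+|I|$ distinct cells. Write $P$ and $P_0$ for the laws of $F$ and $F_0$. Since $t$ is even, the Bonferroni inequalities give
$$\begin{aligned}
P(\text{leaf})&\ge\sum_{|I|<t}(-1)^{|I|}P(Y_I)\ \ge\ \sum_{|I|<t}(-1)^{|I|}P_0(Y_I)-q^{-3t}\\
&\ge P_0(\text{leaf})-\binom Lt q^{-j-t}-q^{-3t}.
\end{aligned}$$

Sum this over the rejecting leaves with fewer than $t$ yes answers. We have $\binom Ltq^{-t}\le(\mathrm e/8)^t$ and $\sum_j\binom Ljq^{-j}\le \mathrm e^{t/8}$. So the total loss is at most
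$$(\mathrm e^{9/8}/8)^t+q^{-t}\le2\cdot2^{-t}.$$

Finally, a union bound over the positions of the first $t$ yes answers shows that the leaves with at least $t$ yes answers have $P_0$-probability at most $\binom Ltq^{-t}\le2^{-t}$. Hence $P(\text{reject})\ge P_0(\text{reject})-3\cdot2^{-t}$. ∎

### 4.2 The reduction

Name two of the labels of $W$ as 0 and 1.

**Proposition 7.** Fix $k\ge2$ and let $N$ be sufficiently large. From an $N$-vertex graph one can compute, in time $O(N^{18})$, a binary instance with $N^{14}\le M\le(2N)^{14}$ and $|X|\le N^3$, together with integers $q$ and $B\ge cq\alpha/k^2$, such that:

1. If the graph has a $k$-clique, then $D(\mathcal H)\le4k^2q$ and $\mathrm{OPT}_W(\mathcal H,M^{-2})\le Ck^2q$.
2. Otherwise every policy, with or without noise, has $\Pr[\text{output}=\theta\text{ and }\tau<B]\le1/8$.

*Proof.* **Parameters.** Let $\ell=\lceil\log N\rceil$, and let $q$ be the power of two in $[\ell^3,2\ell^3)$. Let $t$ be the largest even integer with $q^t\le N$. Then $t=\Theta(\log N/\log\log N)$ and $t\le\ell$. Put
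$$B=\lfloor tq/(32k^2)\rfloor,\qquad \Sigma=[q]^3 .$$

A table stores the following elements of $\Sigma$, each in three cells:

- a *tag* $\phi(v)$ for every vertex $v$;
- a *token* $\psi(\sigma,i,j)$ for every $\sigma\in\Sigma^k$ and $1\le i<j\le k$.

For large $N$, a table has at most $N^2$ bits.

**Hypotheses.** We use the small-bias construction of [AGHP]. The hypotheses are the pairs $(a,b)\in\mathbb F^2$, where $\mathbb F$ is the field of size $2^{7\ell}$. Thus $M=2^{14\ell}$. Bit $i$ of the table of $(a,b)$ is the binary inner product $\langle a^i,b\rangle$.

For a nonempty set $I$ of bit positions, the parity of those bits has bias
$$\Pr_a\Big[\sum_{i\in I}a^i=0\Big]\le N^2/N^7\le q^{-5t}.$$
By Fourier inversion, the table of $\theta$ is $q^{-5t}$-almost uniform.

**Tests and keys.** There are two kinds of ordinary test. In both, $s\in[3]$ and $y\in[q]$.

- A *vertex test* $(v,s,y)$ asks whether $\phi(v)_s=y$.
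- An *edge test* $(\sigma,i,j,v,v',s,y)$ exists only when $vv'$ is an edge. It asks whether
$$\phi(v)=\sigma_i,\qquad\phi(v')=\sigma_j\qquad\text{and}\qquad\psi(\sigma,i,j)_s=y .$$

A key is a tuple $(\sigma,(z_{ij})_{i<j})$ with $\sigma\in\Sigma^k$ and $z_{ij}\in\Sigma$. It is valid iff $z_{ij}=\psi(\sigma,i,j)$ for all $i<j$. Every hypothesis has a valid key.

Since $k$ is fixed and $q$ is polylogarithmic in $N$, the locked instance has $|X|\le N^3$. Each of its entries is computable in polylogarithmic time.

**Completeness without noise.** Let $v_1,\dots,v_k$ be a clique. Find each symbol of each tag $\phi(v_i)$ by trying all $q$ values, and put $\sigma=(\phi(v_1),\dots,\phi(v_k))$. Then find each symbol of each token $\psi(\sigma,i,j)$ in the same way, using the edge $v_iv_j$. This yields a valid key, with which we read the name.

There are at most $3k^2$ searches, each for the unique label 1 among $q$ tests. Hence $D\le3k^2q+14\ell\le4k^2q$.

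**Completeness with noise.** Put $\delta=M^{-3}$. In each search, sweep through the $q$ candidate tests $x$ with $\mathrm{Probe}(x,0,\delta)$ and accept the first that alarms. Give up after $\log(1/\delta)=42\ell$ sweeps. To read a bit of the name, probe it $42\ell$ times and report 1 iff some probe alarms.

The total number of queries is always polylogarithmic in $N$. So the probability that any probe raises a false alarm, or that any 1 is missed in all its probes, is at most $\delta\cdot\mathrm{polylog}\,N\le M^{-2}$.

A search that starts from correct data uses at most two sweeps in expectation, each of expected cost at most $C(q+\ell)$. Reading the name costs at most $C\ell^3\le Cq$. Searches that follow a mistake contribute $o(1)$ to the expectation. Thus $\mathrm{OPT}_W(\mathcal H,M^{-2})\le Ck^2q$.

**Soundness.** Suppose there is no $k$-clique, and consider a procedure as in Lemma 5. Its tests can be answered, and its keys checked, with at most
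$$B\Big(7+3\binom k2\Big)\le4k^2B\le tq/8$$
equality questions. By Lemma 6, we may replace the table by a uniform one at an additive cost of $3\cdot2^{-t}$.

Reveal the uniform table lazily. Whenever a test mentions a vertex, expose its whole tag. Whenever an edge test has $\phi(v)=\sigma_i$ and $\phi(v')=\sigma_j$, expose the whole token $\psi(\sigma,i,j)$. The exposed values determine all the answers, and the unexposed values remain independent and uniform.

At most $2B$ tags are exposed. So two exposed vertices share a tag with probability at most $\binom{2B}2q^{-3}$. Suppose this does not happen.

If all $\binom k2$ tokens of some $\sigma$ were exposed, each $\sigma_i$ would be the tag of a unique exposed vertex $v_i$. The test that exposed $\psi(\sigma,i,j)$ would then show that $v_iv_j$ is an edge, and the $v_i$ would form a $k$-clique. So every listed key must guess an unexposed token, and it is valid with probability at most $q^{-3}$.

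The procedure therefore succeeds with probability at most
$$\frac{2B^2}{q^3}+3\cdot2^{-t}\le\frac1\ell+3\cdot2^{-t}\le\frac18 .$$
Lemma 5 completes the proof. ∎

### 4.3 Proof of Theorems 1(b) and 2

Apply Proposition 7, and let $\epsilon\in[M^{-2},1/2]$. If there is a $k$-clique, both $D$ and $\mathrm{OPT}_W(\mathcal H,\epsilon)$ are at most $Ck^2q$. If there is none, both are at least $3B/8$. The ratio of these bounds is at least $c\alpha/k^4$.

For each fixed $k$, an $o(\alpha)$-approximation therefore decides $k$-Clique for all large $N$. The exponent of its running time does not depend on $k$. This contradicts (C), and proves Theorems 1(b) and 2(a).

Now suppose a policy as in Theorem 2(b) exists. Draw $\theta$ and simulate the policy and the channel. Accept if the policy outputs $\theta$ with $\tau<B$, within 16 times its expected-time bound.

Without a clique, we accept with probability at most $1/8$. With a clique and $N$ large, $\mathbb E\tau\le B/16$. Markov's inequality then shows that we accept with probability at least $\frac12-\frac1{16}-\frac1{16}=\frac38$. A constant number of repetitions contradicts randomized (C). ∎

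## 5. A matching policy

### 5.1 The policy

For a distribution $\rho$ on $\mathcal H$ with full support, let $Q(x)$ be a most probable label of $x$. Define
$$u=1-\max_h\rho_h,\qquad p=\max_x\rho\{h:h(x)\ne Q(x)\}.$$
Then
$$u/M\le p\le u,\qquad p\le1-1/|\mathcal L|.\tag{1}$$
For the first inequality, consider a point that separates the two most probable hypotheses.

> **Policy $G_J$.** Start with $\rho$ uniform. While $p>2^{-J}$, perform a *step*: choose $x$ attaining $p$, run $\mathrm{Probe}(x,Q(x),p/(16|\mathcal L|))$, and update $\rho$ by Bayes' rule using all the observations. Finally, output a most probable hypothesis.

We choose $J$ in Section 5.4. Let $H$ denote entropy, and put $\Phi_h(\rho)=\sqrt{\rho_h(1-\rho_h)}$. Both are concave, so both are nonnegative supermartingales along the run.

**Lemma 8.** Let one step take $\rho$ to $\rho'$.

(a) The step makes at most $C$ queries in expectation.

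(b) $H(\rho)-\mathbb EH(\rho')\ge cp\log(2/p)$.

(c) If $\rho_h>1/2$, then $\mathbb E\Phi_h(\rho')\le\big(1-\frac p{8u}\big)\Phi_h(\rho)$.

*Proof.* (a) By Lemma 4, the expectation is at most $C+Cp\log(2/p)$, which is bounded.

(b) An alarm has probability at least $p/2$. Given an alarm, the event $\theta(x)\ne Q(x)$ has probability $\pi\ge1-1/(8|\mathcal L|)$. By data processing, the information gained is at least $(p/2)\,d(\pi\|p)$, where $d$ is binary relative entropy.

Pinsker's inequality and (1) give $d(\pi\|p)\ge c$. Also $d(\pi\|p)\ge\frac12\log(1/p)-1$. Together these give $d(\pi\|p)\ge c\log(2/p)$.

(c) Here $Q=h$. Let $r=p/u$, and let $\nu$ be $\rho$ conditioned on $\theta\ne h$. Let $P_h$ and $P_\nu$ be the corresponding laws of the step's observations. Bayes' rule gives
$$\mathbb E\Phi_h(\rho')=\Phi_h(\rho)\sum_\omega\sqrt{P_h(\omega)P_\nu(\omega)}.$$
An alarm has probability at most $r/32$ under $P_h$ and at least $r/2$ under $P_\nu$. Group the terms by alarm or pass and apply Cauchy–Schwarz. The sum is at most
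$$1-\tfrac12\big(\sqrt{r/2}-\sqrt{r/32}\big)^2\le1-r/8 .\qquad∎$$

### 5.2 A good competitor forces a good query

Fix any policy $\Pi$ with finite expected length. When $\theta=h$, let $e_h$ be its error probability, $T_h$ its expected length, and $z_h(s)$ the probability that its length exceeds $s$. For a vector $w$, write $\rho\cdot w=\sum_h\rho_hw_h$.

**Lemma 9.** For every $\rho$ with full support:

(a) $u\le\rho\cdot e+\rho\cdot z(s)+ps$ for all $s>0$.

(b) $u\le\rho\cdot e+2p\,(\rho\cdot T)$.

(c) Suppose $\rho_h>1/2$, and let $\nu$ be $\rho$ conditioned on $\theta\ne h$. If $e_h\le1/8$ and $\nu\cdot e\le\kappa\le1/8$, then $u/p\le CT_h/\log(1/\kappa)$.

*Proof.* Parts (a) and (b) adapt the majority-answer argument for noiseless trees (see [Da]).

Draw $\theta\sim\rho$. Independently, generate a *reference run* of $\Pi$ in which each query $x$ is answered from $f_{Q(x)}$. Let $\tau_0\le\infty$ be its length. Let $S$ be the index of its first query with $\theta(x)\ne Q(x)$, with $S=\infty$ if there is none. Given the reference run, $\Pr[S\le s]\le ps$.

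Couple the true run, of length $\tau$, to agree with the reference run until the answer to query $S$. Then $\tau\ge\min(S,\tau_0)$, and the two runs coincide if $S=\infty$. The reference output equals $\theta$ with probability at most $1-u$. Hence
$$u\le\rho\cdot e+\Pr[S<\infty].$$

Since $S<\infty$ implies $\tau\ge S$, we have $\Pr[S<\infty]\le ps+\Pr[\tau>s]$. This proves (a).

For (b), condition on the reference run. Then
$$\mathbb E\min(S,\tau_0)\ge\int_0^{\tau_0}(1-ps)_+\,ds\ge\frac{\min(p\tau_0,1)}{2p}\ge\frac{\Pr[S<\infty]}{2p}.$$
Averaging over the reference run gives (b).

Part (c) is Chernoff's change of measure [Ch]. Let $P_g$ now be the law of the whole run of $\Pi$ under $g$, and let $n_x$ be the expected number of queries to $x$ under $h$. By convexity and the chain rule,
$$\mathrm{KL}\Big(P_h\,\Big\|\,\sum_g\nu_gP_g\Big)\le C\sum_xn_x\,\nu\{g:g(x)\ne h(x)\}\le CT_h\,p/u .$$
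The output is $h$ with probability at least $7/8$ under $P_h$, and at most $\kappa$ under the mixture. So the left side is at least $\frac78\log\frac1\kappa-1\ge\frac12\log\frac1\kappa$. ∎

### 5.3 Counting the steps

**Proposition 10.** Suppose $\Pi$ has error at most $\epsilon\le1/4$ and expected length $\bar T$ under the uniform prior. Let $1\le J\le\lceil\log(M/\epsilon)\rceil$. Then $G_J$ makes at most $C\alpha(\bar T+2^J\epsilon)$ queries in expectation and has error at most $\epsilon+2^{1-J}\bar T$.

*Proof.* Each query carries at most $\log|\mathcal L|$ bits about $\theta$. Fano's inequality therefore gives
$$\bar T\ge c\log M.\tag{2}$$

By Lemma 8(a), it suffices to count steps. A step has *scale* $j\in\{0,\dots,J-1\}$ if $2^{-j-1}<p\le2^{-j}$ at its start. For any stopping time $\xi$, let $\rho^\xi$ be the posterior at that time. Summing Lemma 8(b) gives
$$\mathbb E\,\#\{\text{steps of scale }j\text{ from }\xi\text{ on}\}\le\frac{C2^j}{j+1}\,\mathbb E\big[H(\rho^\xi);\ \xi<\infty\big].\tag{3}$$

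**Coarse steps.** Take $\xi=0$ in (3) and sum over $j\le\log\log M$. These scales contribute at most $C\alpha\log M$ steps. By (2), this is at most $C\alpha\bar T$.

For $j>\log\log M$, define
$$\kappa_j=\tfrac18\,2^{-(J-j)/2},\qquad w^j=e/\kappa_j+2z(2^{j-3}).$$
Call a step of scale $j$ a *search step* if $u\le\rho\cdot w^j$, and a *verification step* otherwise.

**Search steps.** At scale $j$ we have $u\ge p>2^{-j-1}$, so
$$H(\rho)\le u\log(4M/u)\le u(\log M+j+3).$$
Let $\xi$ be the start of the first search step of scale $j$. Since $\rho^\xi$ is the posterior,
$$\mathbb E[u(\rho^\xi);\ \xi<\infty]\le\mathbb E[\rho^\xi\cdot w^j;\ \xi<\infty]\le\mathbb Ew^j_\theta .$$
By (3), the expected number of search steps of scale $j$ is at most $C\alpha2^j\,\mathbb Ew^j_\theta$. Writing $\tau$ for the length of $\Pi$,
$$\sum_{j<J}2^j\,\mathbb Ew_\theta^j\le8\epsilon\sum_{j<J}2^{(J+j)/2}+2\sum_j2^j\Pr[\tau>2^{j-3}]\le C(2^J\epsilon+\bar T).$$
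So the search steps are within the claimed bound.

**Verification steps.** At such a step, $u>2\rho\cdot e+2\rho\cdot z(2^{j-3})$. Lemma 9(a) with $s=2^{j-3}$ gives $u\le u/2+1/8$. So some *leader* $h$ has $\rho_h\ge3/4$.

We also have $(1-u)e_h+u\,(\nu\cdot e)=\rho\cdot e<\kappa_ju$. Thus $e_h\le1/8$ and $\nu\cdot e\le\kappa_j$, and Lemma 9(c) gives
$$u/p\le CT_h/(J-j).\tag{4}$$

Let *group* $(h,i)$ consist of the verification steps with leader $h$ and $2^{-i-1}<u\le2^{-i}$. Here $2\le i<J$, because $2^{-J}<p\le u\le1/4$.

The group is entered with probability at most $4/(3M)$, because on entry $\theta=h$ with conditional probability at least $3/4$. At each step of the group, $\frac12 2^{-i/2}\le\Phi_h\le2^{-i/2}$. Sum the expected decrements of the supermartingale $\Phi_h$ from the time of first entry. By Lemma 8(c),
$$\mathbb E\sum_{\text{steps in group }(h,i)}p/u\le C/M .$$
So if a number $m_{h,i}$ bounds $u/p$ throughout the group, the group has expected size at most $Cm_{h,i}/M$. It remains to find such bounds with $\sum_im_{h,i}\le C\alpha T_h$.

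*Case $\epsilon<M^{-2}$.* Every $e_g$ is at most $M\epsilon\le\sqrt\epsilon\le1/16$. By Lemma 9(c) with $\kappa=\sqrt\epsilon$, we may take $m_{h,i}=CT_h/\log(1/\epsilon)$. Since $J\le2\log(1/\epsilon)$, the sum is at most $CT_h$.

*Case $\epsilon\ge M^{-2}$.* Put $s_i=2^{J-i}/T_h$. Since $p>2^{-J}$, we have $u/p\le s_iT_h$. By (4), $p\ge cu/T_h$, and therefore
$$2^{J-j}\ge2^Jp\ge cs_i .$$
Together with $J-j\ge1$, this gives $J-j\ge c\log(2+s_i)$. Using (4) again, we may take
$$m_{h,i}=CT_h\min\Big\{s_i,\ \frac1{\log(2+s_i)}\Big\}.$$
The $s_i$ form a geometric progression with ratio $1/2$ and fewer than $J\le3\log M+1$ terms. Those with $s_i\le1$ contribute a geometric sum, and the rest contribute a harmonic sum. Hence
$$\sum_im_{h,i}\le CT_h\log(J+1)\le CT_h\log\log M\le C\alpha T_h .$$

Summing over $h$ bounds the expected number of verification steps by $C\alpha\bar T$. This proves the query bound. In particular, $G_J$ stops almost surely.

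**Error.** The error of $G_J$ is the expectation of the final $u$. At that time $p\le2^{-J}$, and the final posterior averages to the uniform prior. Lemma 9(b) gives $\mathbb Eu\le\epsilon+2^{1-J}\bar T$. ∎

### 5.4 Proof of Theorem 3

**Choosing $J$.** The learner does not know the optimum, so it calibrates $J$ by simulation. This uses no real queries.

Put $J_0=\lceil\log(1/\epsilon)\rceil$ and $J_1=\lceil\log(M/\epsilon)\rceil$, and let $U_J$ be the error of $G_J$. By (1), the final $u$ is at most $M2^{-J}$. So $U_{J_1}\le\epsilon$, and for $J\ge J_0$ the final $u$ lies in $[0,M\epsilon]$.

For each $J\in[J_0,J_1]$, average the final $u$ over $O(M^2\gamma^{-2}\log(M/\gamma))$ simulated runs. By Hoeffding's inequality, every estimate is within $\gamma\epsilon/4$ of its $U_J$, except with probability $\gamma/(4M)$. Choose the least $J$ whose estimate is at most $(1+\gamma/2)\epsilon$, or $J_1$ if there is none. Then run $G_J$ on the real target.

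Let $\Pi$ be any policy with error at most $\epsilon$ and finite expected length $\bar T$. Put
$$J^*=\min\Big\{J_1,\ \Big\lceil\log\frac{8\max(\bar T,1)}{\gamma\epsilon}\Big\rceil\Big\}\ge J_0 .$$
By Proposition 10 and the bound on $U_{J_1}$, we have $U_{J^*}\le(1+\gamma/4)\epsilon$.

If the estimates are accurate, then $J\le J^*$ and $U_J\le(1+3\gamma/4)\epsilon$. In that case Proposition 10 and (2) bound the expected number of queries by $C\alpha\bar T/\gamma$.

Otherwise the error is at most $M\epsilon$, and the expected number of queries is at most $C\alpha(\bar T+2M)$. This case has probability at most $\gamma/(4M)$.

Overall, the error is at most $(1+\gamma)\epsilon$ and the cost is at most $C\alpha\bar T/\gamma$. Taking the infimum over $\Pi$ gives the stated ratio.

**Running time.** After $m$ queries, the posterior weights are rationals with $O(m+\log M)$ bits. Each step makes $O(J)$ queries. So it suffices to show that the number of steps has an exponential tail on a polynomial scale.

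Let $\Psi=\sum_{g\ne h}\sqrt{\rho_g\rho_h}$. By (1), $\Psi\le M^2\sqrt u\le M^{5/2}\sqrt p$. Each term of $\Psi$ is a supermartingale. The probed point separates some pair with $\rho_g\ge p/M$ and $\rho_h\ge1/(|\mathcal L|M)$, and the step multiplies that term by at most $\beta$ in expectation.

So each step multiplies $\Psi$ by at most $1-cM^{-4}$ in expectation. Initially $\Psi\le M$, and $\Psi\ge c2^{-J/2}/M$ while the policy runs. Therefore
$$\Pr[\text{more than }m\text{ steps}]\le CM^22^{J/2}(1-cM^{-4})^m .$$

**Small $\epsilon$.** Suppose $\epsilon\le1/(6M)$. The majority of three independent runs of $\Pi$ has error at most
$$3\,\mathbb Ee_\theta^2\le3M\epsilon^2\le\epsilon/2 .$$
Thus $\mathrm{OPT}_W(\mathcal H,\epsilon/2)\le3\,\mathrm{OPT}_W(\mathcal H,\epsilon)$. Apply the policy above with $\epsilon/2$ and $\gamma=1$. ∎

## 6. Limitations

For $\epsilon>1/(6M)$, Theorem 3 enlarges the error by the factor $1+\gamma$. Theorem 2(b) allows this slack, so the two bounds match for that formulation. I do not know whether the slack can be removed.

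Theorem 2 assumes $\epsilon\ge M^{-2}$. Some such restriction is natural, because Chernoff-type tests [Ch] are asymptotically optimal when the class is fixed and $\epsilon\to0$.

The noisy lower bound rests on (C). The reduction of Section 3 loses its gap under noise, and I do not know whether every constant factor is NP-hard for a fixed noisy channel.
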